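\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Risk Aversion Is the Boundary of Tractable Risk Minimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Efficient methods for minimizing the risk of a convex random loss are known for several convex risk measures, and hardness is known for a few nonconvex ones. In this paper, we classify all continuous law-invariant risk functionals of bounded losses. The dividing line is risk aversion, that is, monotonicity in the increasing convex order. This property does not require convexity. Let $R$ be the Lipschitz constant of the loss times the diameter of the feasible set. At any fixed small accuracy and in dimension $n\ge R^2$, the stochastic first-order oracle complexity of a nonconstant functional is $\Theta(R^2)$ if it is risk averse, $\exp\Theta(R^2)$ if it is monotone but not risk averse, and $\exp\Theta(n\ln R)$ otherwise. For two-stage stochastic linear programs we find, for every functional, the exact additive error at which the problem changes from polynomial to NP-hard. We then characterize the dependence on the accuracy $\epsilon$, up to polynomial factors, by a Helly number. This dependence is polynomial for every risk averse nested composition of expectations with H\"older layers, and it is $\exp\Theta(\epsilon^{-1/2})$ for the hardest risk averse Lipschitz functionals.
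\end{abstract}

\noindent\textbf{Keywords} risk averse optimization $\cdot$ stochastic dominance $\cdot$ stochastic approximation $\cdot$ lower complexity bounds $\cdot$ hardness of approximation

\section{Introduction}

In risk minimization one chooses a decision $x$ and judges the random loss $Z_x:=F(x,\xi)$ by a functional $\rho$ of its distribution:
\begin{equation}\label{problem}
\rho^*:=\min_{x\in X}\ \rho(Z_x).
\end{equation}
Here $X\subseteq\R^n$ is convex and compact with diameter at most $D$, and $F(\cdot,\xi)$ is convex and $L$-Lipschitz. If $\rho$ is the expectation and $LD\le R$, then stochastic approximation solves \eqref{problem} to accuracy $\epsilon$ with $O(R^2/\epsilon^2)$ stochastic subgradients in any dimension \cite{NY,NJLS}. We ask for which other functionals a global solution can be found efficiently.

Existing positive answers rest on convexity. Monotone convex risk measures, such as the conditional value-at-risk (CVaR) \cite{RU}, make \eqref{problem} a convex program. Levy, Carmon, Duchi and Sidford \cite{LCDS} give dimension-free bounds for CVaR and $\chi^2$ ambiguity sets. Recent work treats sample average approximation for $\phi$-divergences \cite{Li} and the minimization of optimized certainty equivalents \cite{GPB}. Zhang and Lan \cite{ZL} handle nested compositions whose layers are all convex. Jia, Lan and Zhang \cite{JLZ}, whose work is our starting point, obtain nearly matching upper and lower bounds for the mean-semideviation
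\begin{equation}\label{semidev}
\rho(Z)=\E[Z]+c\,\E^{1/p}\big[(Z-\E[Z])_+^p\big].
\end{equation}
Its outer layer is concave and not Lipschitz, and they remove this layer by a lifting. They assume $c\le1$, so that the whole objective remains convex. For nonconvex compositions, the methods of \cite{GRW,Rus} guarantee only stationarity.

Existing negative answers concern particular functionals. Ahmed \cite{Ahmed} asked which mean-risk objectives are computationally suitable, and proved that the mean-variance criterion makes stochastic programs NP-hard. NP-hardness is also known for the value-at-risk \cite{BR}; see also \cite{CT}. To our knowledge, no necessary and sufficient condition for tractability has been given.

We show that the condition is the classical notion of risk aversion \cite{RS}. Write $U\preceq V$ if $\E[u(U)]\le\E[u(V)]$ for every nondecreasing convex $u$. We call $\rho$ \emph{risk averse} if $U\preceq V$ implies $\rho(U)\le\rho(V)$. We measure the failure of this property by
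\begin{equation}\label{gap}
\Delta(\rho):=\max\{\rho(U)-\rho(V):U\preceq V\}\ \ge 0 .
\end{equation}
Every monotone convex functional is risk averse, but a risk averse functional need not even be quasiconvex. For example, $\E[Z]+\E^{1/2}[(Z-\frac12)_+]$ is at most $0.5$ at the constant $\frac12$ and at a Bernoulli$(0.16)$ variable, while it equals $0.53$ at their average. Mao and Wang \cite{MW} show that cash-invariant risk averse functionals are minima of families of convex risk measures. These families are infinite in general.

\subsection{Our Contributions}

Let $\rho$ be any continuous law-invariant functional of losses in $[0,1]$, and let $N_\rho(\epsilon,R,n)$ be the oracle complexity of \eqref{problem}. Our results are as follows.

First, we prove a trichotomy (Theorem~\ref{thm:tri}). For nonconstant $\rho$, fixed small $\epsilon$, large $R$ and $n\ge R^2$,
\[
N_\rho(\epsilon,R,n)=
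\begin{cases}
\Theta(R^2)&\text{if $\rho$ is risk averse},\\
\exp\Theta(R^2)&\text{if $\rho$ is monotone but not risk averse},\\
\exp\Theta(n\ln R)&\text{if $\rho$ is not monotone}.
\end{cases}
\]
No other growth occurs. In the first case, a single run that does not know $\rho$ serves all risk averse functionals at once (Theorem~\ref{thm:upper}). The functional \eqref{semidev} jumps from the first case to the third as soon as $c>1$.

Second, we determine the approximability of every functional (Theorems~\ref{thm:upper} and~\ref{thm:threshold}). For two-stage stochastic linear programs, any fixed additive error above $\Delta(\rho)$ is attainable in polynomial time, and any fixed error below $\Delta(\rho)$ is NP-hard. The same threshold holds unconditionally when $X$ is accessed through projections.

Third, we settle polynomial solvability for nested compositions of expectations with arbitrary H\"older layers (Theorem~\ref{thm:nested}). If the composition is risk averse, it can be globally minimized with work polynomial in $R$ and $1/\epsilon$, even when neither the layers nor the objective are convex. Otherwise the exponential lower bounds apply.

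Fourth, we characterize the dependence on $\epsilon$ for general risk averse functionals. Up to polynomial factors, it equals a Helly number of the sublevel sets of $\rho$ (Theorem~\ref{thm:helly}). Among Lipschitz functionals, its worst value is $\exp\Theta(\epsilon^{-1/2})$ (Theorem~\ref{thm:worst}).

Several tools come from elsewhere. Testing a finite list of targets is the standard way to approximate a Pareto set \cite{PY}, and it underlies approximation schemes for low-rank objectives \cite{MS}. Dominance over one given benchmark is a convex constraint \cite{DR}, and stochastic methods for such constraints appear in \cite{Dai}. Our use of Helly numbers builds on the centerpoint method of Basu and Oertel \cite{BO}. Other borrowed ideas are credited where they are used.

Section~2 lifts \eqref{problem} to a space of curves. Section~3 gives the algorithms and Section~4 the lower bounds. Section~5 studies the dependence on $\epsilon$, and Section~6 concludes.

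\subsection{Notations and Assumptions}

We use the Euclidean norm and write $\Pi_X$ for the projection onto $X$. The letter $C$ denotes absolute constants whose value may change.

Losses take values in $[0,1]$, except in Section~\ref{sec:helly}. Other bounded ranges reduce to this one by rescaling. The distance $W_1$ between two laws is the least value of $\E|U-V|$ over their couplings. It is also the $L_1$ distance between their distribution functions. A \emph{risk functional} is a $W_1$-continuous real function of the law. The space of laws is compact, so the modulus
\[
\omega(\delta):=\max\{|\rho(U)-\rho(V)|:W_1(U,V)\le\delta\}
\]
tends to $0$ with $\delta$. We call $\rho$ \emph{monotone} if $U\le V$ almost surely implies $\rho(U)\le\rho(V)$. Risk averse functionals are monotone.

We use Strassen's theorem \cite[Section 4.A]{SS}: $U\preceq V$ if and only if the two laws have a coupling with $\E[V\mid U]\ge U$. If the means are equal, this coupling has $\E[V\mid U]=U$. Averages of conditionally independent copies of $V$ converge to $\E[V\mid U]$, which explains why monotone convex functionals are risk averse.

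An \emph{instance} with parameters $R\ge1$ and $n$ consists of $X$, the law of $\xi$, and a measurable loss $F$ that is convex in $x$. It has measurable subgradients with $\|F'(x,\xi)\|\le L$, and $LD\le R$. A call to the oracle at $x\in X$ returns $(F(x,\xi),F'(x,\xi))$ for a fresh sample $\xi$. Methods know $\rho$, $X$, $L$ and $D$, and may be adaptive and randomized. A point $\bar x\in X$ is \emph{$\epsilon$-optimal} if $\rho(Z_{\bar x})\le\rho^*+\epsilon$. We define $N_\rho(\epsilon,R,n)$ as the least number of calls with which some method finds such a point with probability at least $2/3$ on every instance. We write $x^*$ for a minimizer of \eqref{problem}.

A \emph{two-stage linear program} is an instance given explicitly by rational data. Here $X$ is a polytope, the scenarios and their probabilities are listed, and
\[
F(x,\xi)=\min_y\{y_1:A_\xi x+B_\xi y\ge e_\xi\}
\]
is promised to lie in $[0,1]$ on $X$. In statements about polynomial time and NP-hardness for these programs, $\rho$ and $\epsilon$ are fixed and $R$ is unrestricted.

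\section{Lifting Formulation for General Risk Functionals}

In this section, we introduce a whole curve as an auxiliary variable. The decision $x$ then appears only in convex constraints, and all nonconvexity is confined to a compact set that does not depend on the instance.

\subsection{Tail Curves}

Let $q_Z:[0,1]\to[0,1]$ be a nonincreasing function whose law under Lebesgue measure is that of $Z$. The \emph{tail curve} of $Z$ is
\begin{equation}\label{curve}
a_Z(\alpha):=\int_0^\alpha q_Z(u)\,du=\min_{\tau\in[0,1]}\big\{\alpha\tau+\E[(Z-\tau)_+]\big\},\qquad \alpha\in[0,1].
\end{equation}
It is $\alpha$ times the CVaR at level $\alpha$. The following facts are standard \cite{RU,OR,SS}. The minimum in \eqref{curve} is attained at $\tau=q_Z(\alpha)$, we have $\E[(Z-t)_+]=\max_\alpha\{a_Z(\alpha)-\alpha t\}$, and
\[
U\preceq V\iff \E[(U-t)_+]\le\E[(V-t)_+]\ \text{for all }t\iff a_U\le a_V .
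\]
By \eqref{curve}, $a_Z(\alpha)$ is convex in the random variable $Z$ and concave in its law.

The tail curves form the set $\cA$ of concave, nondecreasing, $1$-Lipschitz functions on $[0,1]$ that vanish at $0$. The map from laws to curves is a bijection with $\|a_U-a_V\|_\infty\le W_1(U,V)$, hence a homeomorphism. We may therefore regard $\rho$ as a continuous function on $\cA$. Write $a_x:=a_{Z_x}$. For risk averse $\rho$, problem \eqref{problem} is equivalent to
\begin{equation}\label{lifted}
\min\{\rho(b):\ x\in X,\ b\in\cA,\ a_x\le b\}.
\end{equation}
The next two lemmas show that the constraint may be relaxed slightly and that $b$ may be restricted to a finite set.

\begin{lemma}\label{lem:relax}
If $a,b\in\cA$ and $a\le b+\delta$, then $\rho(a)\le\rho(b)+\Delta(\rho)+\omega(\delta)$.
\end{lemma}
\begin{proof}
Let $U$ and $V$ have curves $a$ and $b$. Then $\E[(U-t)_+]\le\E[(V-t)_+]+\delta$ for all $t$. If $\E[U]\le\delta$, put $U'=0$. Otherwise choose $s$ with $\E[(U-s)_+]=\delta$ and put $U'=\min\{U,s\}$. In the latter case $\E[(U'-t)_+]$ equals $\E[(U-t)_+]-\delta$ for $t<s$ and vanishes for $t\ge s$. In both cases $U'\preceq V$ and $\E|U-U'|\le\delta$. Thus $\rho(U)\le\rho(U')+\omega(\delta)\le\rho(V)+\Delta(\rho)+\omega(\delta)$.
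\end{proof}

From now on, given $\delta\in(0,1)$, we set $K:=\lceil4/\delta\rceil$ and $\alpha_k:=k/K$.

\begin{lemma}\label{lem:net}
There is a finite set $\cN_\delta\subseteq\cA$ with $\Lambda_\delta:=1+\ln|\cN_\delta|\le C\delta^{-1/2}$ such that every $a\in\cA$ has some $a^+\in\cN_\delta$ with $a\le a^+\le a+\delta$. Each member of $\cN_\delta$ is the curve of a loss with $K$ equally likely outcomes, all multiples of $1/K$.
\end{lemma}
\begin{proof}
By Bronshtein's theorem \cite{Bro}, the convex $1$-Lipschitz functions from $[0,1]$ to $[-1,1]$ are covered by $\exp(C\delta^{-1/2})$ uniform balls of radius $\delta/8$. Hence $\cA$ contains a $\delta/4$-net of at most this size. Replace each net point $b$ by $b'(\alpha)=\min\{b(\alpha)+\delta/4,\alpha\}$, which lies in $\cA$. If $\|a-b\|_\infty\le\delta/4$, then $a\le b'\le a+\delta/2$.

Let $q$ be the quantile function of $b'$. On each interval $(\alpha_{k-1},\alpha_k]$, replace $q$ by $q(\alpha_{k-1})$ rounded up to a multiple of $1/K$. This raises $q$ pointwise and raises its integral by at most $2/K\le\delta/2$. The resulting curves form $\cN_\delta$.
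\end{proof}

\subsection{Convex-Concave Stochastic Saddle Point Problem}

We test the constraint in \eqref{lifted} at the points $\alpha_k$, with one threshold $\tau_k$ for each point. The optimal thresholds are nonincreasing in $k$. As in online isotonic regression \cite{KKM}, we write them as $\tau_k(w)=\sum_{j\ge k}w_j$, where $w=(w_0,\dots,w_K)$ is a probability vector. Every nonincreasing vector in $[0,1]^K$ has this form. The functions
\[
G_k(x,w,\xi):=\alpha_k\tau_k(w)+(F(x,\xi)-\tau_k(w))_+\in[0,1],\qquad k=1,\dots,K,
\]
are jointly convex in $(x,w)$. By \eqref{curve},
\begin{equation}\label{Gk}
\E[G_k(x,w,\xi)]\ge a_x(\alpha_k),\quad\text{with equality for all $k$ at some }w=w(x).
\end{equation}
For a finitely supported probability measure $\lambda$ on $(0,1]$, write $\ip{\lambda}{a}=\int a\,d\lambda$. We identify probability vectors in $\R^K$ with measures on $\{\alpha_1,\dots,\alpha_K\}$. For a target $b$, the least violation of the constraint on the grid is then
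\begin{equation}\label{saddle}
\min_{x,w}\max_\lambda\ \sum_{k=1}^K\lambda_k\big(\E[G_k(x,w,\xi)]-b(\alpha_k)\big).
\end{equation}

\section{Algorithm Design and Analysis}

In this section, we build a stochastic test for the constraint in \eqref{lifted} and derive the upper bounds for all three classes of functionals.

\subsection{Stochastic Mirror Descent Test}

Algorithm~\ref{alg:test} applies stochastic mirror descent \cite{NJLS} to \eqref{saddle}. For use in Section~5, it takes a set $\cB$ of targets. This is any nonempty compact set of continuous nondecreasing functions from $[0,1]$ to $[0,2]$.

\begin{algorithm}[ht]
\caption{The Dominance Test}\label{alg:test}
\begin{algorithmic}
\State \textbf{Input:} $\cB$ and $\delta,\beta\in(0,1)$.
\State Set $\Gamma=\ln((K+1)/\beta)$, $T=\lceil(R+4\sqrt\Gamma)^2/\delta^2\rceil$ and $\eta=\sqrt{\Gamma/T}$.
\State Pick $x_1\in X$, and let $w_1$ and $\lambda_1$ be uniform.
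\For{$t=1,\dots,T$}
\State Choose $b_t\in\arg\max_{b\in\cB}\ip{\lambda_t}{b}$ and call the oracle at $x_t$.
\State Set $I_{t,k}=\mathbf 1\{F(x_t,\xi_t)>\tau_k(w_t)\}$ and $g_{t,k}=G_k(x_t,w_t,\xi_t)-b_t(\alpha_k)$.
\State $x_{t+1}=\Pi_X\big(x_t-\frac{D}{L\sqrt T}(\sum_k\lambda_{t,k}I_{t,k})F'(x_t,\xi_t)\big)$.
\State $w_{t+1,j}\propto w_{t,j}\exp\big(-\eta\sum_{k=1}^j\lambda_{t,k}(\alpha_k-I_{t,k})\big)$ and $\lambda_{t+1,k}\propto\lambda_{t,k}\exp(\eta g_{t,k})$.
\EndFor
\State \textbf{Output:} the averages $\bar x,\bar\lambda,\bar b$ over $t\le T$. \emph{Accept} if $\hat g:=\frac1T\sum_{t,k}\lambda_{t,k}g_{t,k}\le\delta$, and \emph{reject} otherwise.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:test}
Fix any $x^\circ\in X$. With probability at least $1-\beta$, both of the following hold.
\begin{itemize}
\item[(a)] If Algorithm~\ref{alg:test} accepts, then $a_{\bar x}\le\bar b+3\delta$.
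\item[(b)] If it rejects, then $\ip{\bar\lambda}{a_{x^\circ}}>\ip{\bar\lambda}{b}$ for every $b\in\cB$.
\end{itemize}
\end{lemma}
\begin{proof}
We use two standard pathwise regret bounds \cite{CL,NJLS}. Projected gradient descent with the stated step and gradients of norm at most $L$ has regret at most $LD\sqrt T$. Exponential weights on $M$ coordinates, with payoffs in an interval of length $B$, has regret at most $(\ln M)/\eta+\eta B^2T/8$.

The updates of $x$ and $w$ use a joint subgradient of $\sum_k\lambda_{t,k}G_k(\cdot,\cdot,\xi_t)$. Its $x$-part has norm at most $L$, and its $w$-coordinates lie in $[-1,1]$. Also $g_{t,k}\in[-2,1]$. With $w^\circ=w(x^\circ)$, we obtain
\begin{align}
\frac1T\sum_{t,k}\lambda_{t,k}\big(G_k(x_t,w_t,\xi_t)-G_k(x^\circ,w^\circ,\xi_t)\big)&\le\frac{R}{\sqrt T}+2\eta,\label{reg1}\\
\frac1T\sum_tg_{t,k}&\le\hat g+3\eta\quad\text{for every }k.\label{reg2}
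\end{align}

The points $x_t,w_t,\lambda_t$ are determined before $\xi_t$ is drawn. By the Azuma--Hoeffding inequality, each of the following $K+1$ inequalities fails with probability at most $e^{-2T\eta^2}\le\beta/(K+1)$:
\begin{align}
\frac1T\sum_t\E_\xi[G_k(x_t,w_t,\xi)]&\le\frac1T\sum_tG_k(x_t,w_t,\xi_t)+\eta,\qquad k=1,\dots,K,\label{az1}\\
\frac1T\sum_{t,k}\lambda_{t,k}G_k(x^\circ,w^\circ,\xi_t)&\le\ip{\bar\lambda}{a_{x^\circ}}+\eta.\label{az2}
\end{align}
Suppose that all of them hold. Note that $R/\sqrt T+4\eta\le\delta$.

By \eqref{Gk} and convexity, $a_{\bar x}(\alpha_k)$ is at most the left side of \eqref{az1}. Hence \eqref{reg2} gives $a_{\bar x}(\alpha_k)\le\bar b(\alpha_k)+\hat g+4\eta$. On acceptance this yields $a_{\bar x}(\alpha_k)\le\bar b(\alpha_k)+2\delta$, which is trivially true for $k=0$ as well. Since $a_{\bar x}$ is $1$-Lipschitz and $\bar b$ is nondecreasing, (a) follows.

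By \eqref{reg1}, \eqref{az2} and the choice of $b_t$, every $b\in\cB$ satisfies
\[
\hat g\le\ip{\bar\lambda}{a_{x^\circ}}-\frac1T\sum_t\ip{\lambda_t}{b_t}+\delta\le\ip{\bar\lambda}{a_{x^\circ}-b}+\delta .
\]
This proves (b).
\end{proof}

\subsection{One Method for All Risk Functionals}

\begin{theorem}\label{thm:upper}
Let $\delta\in(0,1)$.
\begin{itemize}
\item[(a)] There is a method that does not use $\rho$, makes at most $e^{C/\sqrt\delta}R^2$ oracle calls and projections, and returns a finite list of decisions. With probability at least $2/3$, simultaneously for all risk functionals $\rho$, one can select from this list, without further calls, a point $\bar x$ with
\begin{equation}\label{guarantee}
\rho(Z_{\bar x})\le\rho^*+\Delta(\rho)+\omega(4\delta).
\end{equation}
\item[(b)] For fixed $\rho$ and $\delta$, a point satisfying \eqref{guarantee} can be computed in deterministic polynomial time for two-stage linear programs.
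\end{itemize}
\end{theorem}
\begin{proof}
(a) For every $b\in\cN_\delta$, run Algorithm~\ref{alg:test} with $\cB=\{b\}$ and $\beta=1/(3|\cN_\delta|)$. List the accepted targets $b$ with their outputs $\bar x_b$. Each run has $T\le C(R^2+\delta^{-1/2})/\delta^2$, which gives the stated count.

Call $b$ \emph{attainable} if $a_x\le b$ for some $x\in X$. In Lemma~\ref{lem:test}, take $x^\circ$ to be such a point when one exists. With probability at least $2/3$, every attainable $b$ is then accepted, and every accepted $b$ has $a_{\bar x_b}\le b+3\delta$. This event does not involve $\rho$.

Given $\rho$, select the accepted target that minimizes
\[
\bar\rho(b):=\max\{\rho(a):a\in\cA,\ a\le b+3\delta\}.
\]
The target $a_{x^*}^+$ is attainable, so the selected point satisfies $\rho(Z_{\bar x_b})\le\bar\rho(b)\le\bar\rho(a_{x^*}^+)$. Any $a\le a_{x^*}^++3\delta$ satisfies $a\le a_{x^*}+4\delta$. Lemma~\ref{lem:relax} now gives \eqref{guarantee}.

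(b) Replace the test by the linear feasibility problem
\begin{gather*}
x\in X,\qquad A_\xi x+B_\xi y_\xi\ge e_\xi,\qquad 0\le\tau_k\le1,\\
s_{k,\xi}\ge\max\{0,y_{\xi,1}-\tau_k\},\qquad \alpha_k\tau_k+\sum_\xi\P(\xi)s_{k,\xi}\le b(\alpha_k).
\end{gather*}
By \eqref{curve}, it is feasible when $b$ is attainable, and any solution has $a_x\le b+1/K$. The set $\cN_\delta$, sorted by $\bar\rho$, is a fixed finite table of rational data. The argument of (a) applies.
\end{proof}

The proof also shows that every $x\in X$ is matched by a listed point with $a_{\bar x_b}\le a_x+4\delta$. The list therefore approximates the entire efficient frontier of second-order stochastic dominance, and its size depends only on $\delta$.

\subsection{Functionals That Are Not Risk Averse}

To reach errors below $\Delta(\rho)$ we use exponential search. For monotone $\rho$, it suffices to guess one bit per step of stochastic gradient descent. Guessing the updates of an online method is a known device in agnostic learning; see, e.g., \cite{DKM}.

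\begin{lemma}\label{lem:search}
Let $\delta\in(0,1)$ satisfy $\omega(\delta)\le\epsilon/3$. Then $N_\rho(\epsilon,R,n)\le(2R/\delta)^{Cn}$. If $\rho$ is monotone, then also $N_\rho(\epsilon,R,n)\le\exp(CR^2/\delta^2)$.
\end{lemma}
\begin{proof}
Suppose that we have $M$ candidates and that, with probability at least $5/6$, one of them has risk at most $\rho^*+\omega(\delta)$. Sample the loss $s=\lceil\ln(12M)/(2\delta^2)\rceil$ times at each candidate. By the Dvoretzky--Kiefer--Wolfowitz inequality \cite{Mas}, each empirical distribution function is uniformly within $\delta$ of the true one, except with probability $2e^{-2s\delta^2}\le1/(6M)$. Hence, with probability at least $2/3$, the candidate of least empirical risk is $3\omega(\delta)$-optimal.

For the first bound, take a $(\delta/L)$-net of $X$ with $M\le(1+2R/\delta)^n$ points.

For the second, let $T=\lceil4R^2/\delta^2\rceil$. One trial outputs the average $\bar x$ of the first $T$ iterates of
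\[
x_{t+1}=\Pi_X\Big(x_t-\tfrac{D}{L\sqrt T}\,\chi_tF'(x_t,\xi_t)\Big),
\]
where the $\chi_t$ are independent fair bits. Consider the event that $\chi_t=\mathbf 1\{F(x_t,\xi_t)>F(x^*,\xi_t)\}$ for all $t\le T$. Given the samples, exactly one bit string has this property. The event therefore has probability $2^{-T}$ and is independent of the samples.

On this event, the trial is stochastic gradient descent on the convex function $\psi(x)=\E[(Z_x-Z_{x^*})_+]$, which vanishes at $x^*$. The conditional mean of $\psi(\bar x)$ is thus at most $R/\sqrt T\le\delta/2$. By Markov's inequality, a trial has $\psi(\bar x)\le\delta$ with probability at least $2^{-T-1}$. In that case monotonicity gives
\[
\rho(Z_{\bar x})\le\rho(\max\{Z_{\bar x},Z_{x^*}\})\le\rho^*+\omega(\delta).
\]
With $M=2^{T+2}$ independent trials, all of them fail with probability at most $e^{-2}<1/6$.
\end{proof}

\section{Lower Complexity Bounds}

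In this section, we show that any violation of risk aversion produces hard instances. We hide a good decision at the tip of a thin spike. This device is classical for nonconvex minimization \cite{NY} and for estimating the radii of convex bodies \cite{BGK}. Our task is to arrange, for an arbitrary $\rho$, that no decision outside the spike is good.

\subsection{Hiding a Good Decision}

\begin{lemma}\label{lem:hide}
Let $F_0$ and $F_v$ define instances with common $X$, $L$, $D$ and law of $\xi$, where the index $v$ is random. Suppose that:
\begin{itemize}
\item[(i)] for each $x\in X$, with probability at least $1-\theta$ over $v$, the values and subgradients of $F_0$ and $F_v$ at $x$ agree for all $\xi$;
\item[(ii)] $\min_x\rho(F_0(x,\xi))>\min_x\rho(F_v(x,\xi))+\epsilon$ for every $v$.
\end{itemize}
Then $N_\rho(\epsilon,R,n)\ge2/(3\theta)-1$.
\end{lemma}
\begin{proof}
Run a method with $N$ calls on $F_0$ and on $F_v$, using the same random bits and samples. The run on $F_0$ is independent of $v$. So with probability at least $1-(N+1)\theta$, the two instances agree at all of its queries and at its output. The two runs then coincide, and by (ii) the output is not $\epsilon$-optimal for $F_v$. Success with probability $2/3$ requires $(N+1)\theta\ge2/3$.
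\end{proof}

This bound remains valid if each call reveals the values and subgradients of all scenarios.

Let $\Sigma\subseteq\R^{mr}$ be the set of $x=(x_1,\dots,x_m)$ in which each $x_i$ is a probability vector in $\R^r$, with $r\ge2$. Its diameter is $\sqrt{2m}$. Let $x^0$ be its center. For $x\in\Sigma$ we have $\|x-x^0\|\le\sqrt m$ and
\begin{equation}\label{pyth}
\tfrac1m\|x\|^2=\tfrac1r+\tfrac1m\|x-x^0\|^2 .
\end{equation}
For $\sigma\in(0,1)$ and a vertex $v$ of $\Sigma$, define
\[
Q_0=\{x\in\Sigma:\|x-x^0\|\le\sigma\sqrt m\},\qquad Q_v=\mathrm{co}(Q_0\cup\{v\}).
\]

\begin{lemma}\label{lem:vertex}
If $v$ is a uniformly random vertex, then $\P(\Pi_{Q_v}x\ne\Pi_{Q_0}x)\le e^{-\sigma^2m}$ for every $x\in\R^{mr}$.
\end{lemma}
\begin{proof}
Let $y=\Pi_{Q_0}x$. The projections agree if $\ip{x-y}{v-y}\le0$. Since $x^0\in\Sigma$ is interior to the ball, we can write $x-y=u+t(y-x^0)$, where $u$ is normal to $\Sigma$ at $y$ and $t\ge0$. Moreover, $t=0$ unless $\|y-x^0\|=\sigma\sqrt m$. As $\ip{u}{v-y}\le0$, only the case $t>0$ matters.

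In that case $e=(y-x^0)/(\sigma\sqrt m)$ is a unit vector, and it suffices that $\ip{e}{v-x^0}\le\sigma\sqrt m$. This inner product is a sum of $m$ independent centered terms. The $i$th term lies in an interval of length at most $\sqrt2\|e_i\|$. Hoeffding's inequality gives the bound.
\end{proof}

Put $d_v(x)=\mathrm{dist}(x,Q_v)/\sqrt m$, and define $d_0$ likewise. These functions are convex. As the subgradient of $d_v$ we take $0$ on $Q_v$, and elsewhere the vector of length $1/\sqrt m$ in the direction $x-\Pi_{Q_v}x$. The value and subgradient are determined by the projection, so Lemma~\ref{lem:vertex} applies to them. On $\Sigma$,
\begin{equation}\label{dist}
0\le d_v\le d_0\le1\qquad\text{and}\qquad\|x-x^0\|\le(\sigma+d_0(x))\sqrt m .
\end{equation}

\subsection{The Trichotomy}

\begin{theorem}\label{thm:tri}
For every nonconstant risk functional $\rho$ there are $\epsilon_0>0$ and $R_0$ such that the following hold for all $\epsilon\in(0,\epsilon_0]$, $R\ge R_0$ and $n\ge R^2$. The implied constants depend only on $\rho$ and $\epsilon$.
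\begin{itemize}
\item[(a)] If $\rho$ is risk averse, then $N_\rho(\epsilon,R,n)=\Theta(R^2)$.
\item[(b)] If $\rho$ is monotone but not risk averse, then $\ln N_\rho(\epsilon,R,n)=\Theta(R^2)$.
\item[(c)] If $\rho$ is not monotone, then $\ln N_\rho(\epsilon,R,n)=\Theta(n\ln R)$.
\end{itemize}
\end{theorem}
\begin{proof}
The upper bounds follow from Theorem~\ref{thm:upper} and Lemma~\ref{lem:search}. We prove the lower bounds. Instances of smaller dimension are embedded in $\R^n$.

\emph{(a)} Since $\rho$ is monotone and nonconstant, $\epsilon_0:=(\rho(1)-\rho(0))/2$ is positive. Choose $r\ge2$ with $\omega(4/r)<\epsilon_0$, and let $m=\lfloor R^2/r\rfloor$. Take $X=\Sigma$, let $\xi=i$ be uniform on $\{1,\dots,m\}$, and put $F_v(x,i)=1-\ip{v_i}{x_i}$ for a uniformly random vertex $v$. Then $LD=\sqrt{2m}\le R$ and $\rho^*=\rho(0)$.

Consider a method with $N\le m/r$ calls and output $\hat x$. Given the sampled indices, $\hat x$ is independent of each block $v_i$ that was not sampled. Hence
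\[
\E\Big[\frac1m\sum_i\ip{v_i}{\hat x_i}\Big]\le\frac Nm+\frac1r\le\frac2r .
\]
With probability at least $1/2$ we therefore have $W_1(Z_{\hat x},1)\le4/r$, and then $\rho(Z_{\hat x})>\rho^*+\epsilon_0$. Thus $N_\rho(\epsilon_0,R,n)>m/r$.

\emph{(b)} Take $U\preceq V$ with $\rho(V)<\rho(U)$, coupled by Strassen's theorem. By monotonicity we may replace $U$ by $\E[V\mid U]$, so that $\E[V\mid U]=U$. By continuity we may multiply both variables by $1-\gamma$ for a small $\gamma>0$. They now take values in $[0,1-\gamma]$, and $\ell:=\rho(V)<\rho(U)$.

We first move to a position at which any upward shift of the loss strictly raises the least risk. Let $\cK$ be the compact set of laws on $[0,1-\gamma]$ with $U\preceq Z$ and $\E[Z]=\E[U]$. The function
\[
\phi(t)=\min_{Z\in\cK}\rho(t+(1-t)Z),\qquad t\in[0,1],
\]
is continuous, and $\phi(0)\le\ell<\rho(U)\le\rho(1)=\phi(1)$. Let $t_0<1$ be the largest $t$ with $\phi(t)\le\ell$. Replace $V$ by a minimizer in the definition of $\phi(t_0)$, again coupled so that $\E[V\mid U]=U$. Fix $r$ large and $\sigma$ small enough that
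\[
\rho(U)-\omega\big(\sqrt{1/r+4\sigma^2}\big)\ge\tfrac12(\rho(U)+\ell).
\]

Let $m=\lfloor R^2/(8r)\rfloor$ and $X=\Sigma$. Let $\xi=(i,V_1,\dots,V_r)$, where the $V_j$ are conditionally independent copies of $V$ given $U$, and $i$ is an independent uniform index. Define
\[
Y_x=\sum_{j=1}^rx_{ij}V_j,\qquad F_v(x,\xi)=t_0+(1-t_0)\big(Y_x+\gamma d_v(x)\big),
\]
and define $F_0$ with $d_0$ in place of $d_v$. These losses are convex, take values in $[0,1]$, and have subgradients of norm at most $2\sqrt r$. Hence $LD\le\sqrt{8rm}\le R$. At $x=v$ we have $d_v=0$ and $Y_v$ has the law of $V$, so the optimal risk of $F_v$ is at most $\ell$.

We now bound the risk of $F_0$ at any $x\in\Sigma$. Since $\E[Y_x\mid U]=U$, the law of $Y_x$ lies in $\cK$. There are two cases.
\begin{itemize}
\item If $d_0(x)\le\sigma$, then conditional independence, \eqref{pyth} and \eqref{dist} give $\E[(Y_x-U)^2]\le\|x\|^2/m\le1/r+4\sigma^2$. Since $F_0\ge Y_x$, the risk is at least $\frac12(\rho(U)+\ell)>\ell$.
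\item If $d_0(x)>\sigma$, put $t_1=t_0+(1-t_0)\gamma\sigma\in(t_0,1)$. Then $F_0\ge t_1+(1-t_1)Y_x$, so the risk is at least $\phi(t_1)>\ell$.
\end{itemize}
Both gaps are independent of $m$. Let $\epsilon_0$ be half of the smaller one. Lemmas~\ref{lem:hide} and~\ref{lem:vertex} give $N_\rho(\epsilon_0,R,n)\ge\frac23e^{\sigma^2m}-1$.

\emph{(c)} Take $\xi=(U,V)$ with $U\le V$ and $\epsilon_0:=(\rho(U)-\rho(V))/2>0$. Let $X$ be the unit ball, let $L=R/2>2$, and let $v$ be uniform on the unit sphere. Put
\[
F_0(x,\xi)=U,\qquad F_v(x,\xi)=U+(V-U)\big(1-L(1-\ip{v}{x})\big)_+ .
\]
These losses are convex, $L$-Lipschitz and $[0,1]$-valued, and $F_v(v,\xi)=V$. They agree near $x$ unless $\ip{v}{x}\ge1-1/L$.

For a unit vector $e$ and $t\in[0,1]$, the cap $\{\ip{v}{e}\ge t\}$ has measure proportional to $\int_0^su^{n-2}(1-u^2)^{-1/2}du$, where $s=\sqrt{1-t^2}$. Rescaling $u$ by $s$ and comparing with the hemisphere shows that this measure is at most $s^{n-1}$. Lemma~\ref{lem:hide} therefore applies with $\theta=(4/R)^{(n-1)/2}$.
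\end{proof}

The lower bounds in (b) and (c) use only lower semicontinuity of $\rho$, so the one in (b) also covers the value-at-risk. Suppose next that $\rho$ is as in (b) and is Lipschitz and positively homogeneous. Multiplying the hard losses by $\epsilon/\epsilon_0$ and using Lemma~\ref{lem:search} gives $\ln N_\rho=\Theta(R^2/\epsilon^2)$ for small $\epsilon$ and large $n$, with constants that depend on $\rho$ alone.

For the mean-semideviation \eqref{semidev} with $c>1$, a Bernoulli$(1-s)$ loss has risk $1-s+cs(1-s)^{1/p}$. This exceeds $\rho(1)=1$ for small $s$, so case (c) applies. The restriction $c\le1$ in \cite{JLZ} is thus necessary for any method with a dimension-free guarantee.

\subsection{The Exact Approximation Threshold}

We now show that the term $\Delta(\rho)$ in \eqref{guarantee} cannot be reduced for any functional. We use the hardness of Label Cover \cite{ALMSS,Raz}, in the following form. An instance is a bipartite graph with a map $\pi_e:\{1,\dots,r\}\to\{1,\dots,r\}$ on each edge $e=(i,i')$. A labeling of the vertices satisfies $e$ if $\pi_e$ sends the label of $i$ to the label of $i'$. For every $\gamma\in(0,1)$ there is an $r$ for which it is NP-hard to distinguish the case where some labeling satisfies all edges from the case where no labeling satisfies more than a fraction $\gamma$ of them. We encode these constraints as linear equations, as in \cite{GRSW}.

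\begin{theorem}\label{thm:threshold}
Let $\rho$ be a risk functional and let $0<\epsilon<\Delta(\rho)$.
\begin{itemize}
\item[(a)] It is NP-hard to find an $\epsilon$-optimal point of a two-stage linear program.
\item[(b)] Suppose that $X$ is available only through a projection oracle. For large $R$ and $n\ge R^2$, finding an $\epsilon$-optimal point with probability $2/3$ requires $\exp\Omega(R^2)$ projections, even if $F$ and the law of $\xi$ are known.
\end{itemize}
\end{theorem}
\begin{proof}
Take a pair with $\E[V\mid U]\ge U$ and $\rho(U)-\rho(V)>\epsilon$. Rounding $U$ down and $V$ up to a fine rational grid preserves both properties. The joint laws on this grid with $\E[V\mid U]\ge U$ form a rational polytope. By continuity we may therefore assume that the probabilities are rational too. Choose a rational $\gamma\in(0,1)$ with
\begin{equation}\label{gamma}
\rho(U)-\omega(2\sqrt\gamma)>\rho(V)+\epsilon .
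\end{equation}

Let $\kappa=U/\E[V\mid U]\in[0,1]$, with $0/0=0$. Let $V_1,\dots,V_r$ be conditionally independent copies of $V$ given $U$. For a probability vector $p\in\R^r$, define
\[
H(p)=\sum_{j=1}^r\big(\kappa p_j+(1-\kappa)(2p_j-1)_+\big)V_j .
\]
This function is convex, piecewise linear and $2\sqrt r$-Lipschitz. It lies in $[0,1]$ because $(2p_j-1)_+\le p_j^2\le p_j$. At a vertex of the simplex it has the law of $V$. Since $\E[\kappa V_j\mid U]=U$, we also have
\begin{equation}\label{H}
\E|H(p)-U|\le\E\Big|\sum_jp_j(\kappa V_j-U)\Big|+\sum_jp_j^2\le2\|p\| .
\end{equation}

For $x\in\Sigma$, let $F(x,\xi)=H(x_i)$, where $\xi=(i,U,V_1,\dots,V_r)$ and the index $i$ is independent of the rest. Call $x$ \emph{diffuse} if $\E_i\|x_i\|^2\le\gamma$. By \eqref{H}, a diffuse point has $W_1(Z_x,U)\le2\sqrt\gamma$. So by \eqref{gamma}, if some vertex of $\Sigma$ is feasible, then no diffuse point is $\epsilon$-optimal.

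\emph{(a)} Take a Label Cover instance for this $\gamma$, and let $i$ be the left endpoint of a uniformly random edge. The decision consists of a probability vector $x_i$ for each left vertex and a probability vector $x'_{i'}$ for each right vertex. The polytope $X$ requires, for every edge $e=(i,i')$, that $x'_{i'}$ be the image of $x_i$ under $\pi_e$. With the loss $F$, this is a two-stage linear program of polynomial size.

If some labeling satisfies all edges, it gives a feasible point whose $x$-part is a vertex of $\Sigma$. In general, given any feasible point, label the vertices independently according to their vectors. An edge $e=(i,i')$ is satisfied with probability
\[
\sum_jx_{ij}\,x'_{i',\pi_e(j)}\ge\|x_i\|^2 .
\]
Hence, if no labeling satisfies more than a fraction $\gamma$ of the edges, every feasible point is diffuse. We can thus distinguish the two cases. We answer that the instance is satisfiable exactly when $X$ is nonempty and the returned $\epsilon$-optimal point is not diffuse.

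\emph{(b)} Take $r\ge2/\gamma$, $\sigma^2=\gamma/2$ and $m=\lfloor R^2/(8r)\rfloor$, and let $i$ be uniform. Let $X=Q_v$ for a uniformly random vertex $v$. By \eqref{pyth}, all points of $Q_0$ are diffuse. Couple the runs on $Q_0$ and $Q_v$ as in Lemma~\ref{lem:hide}. By Lemma~\ref{lem:vertex}, with probability at least $1-(N+1)e^{-\sigma^2m}$ the projections agree at all $N$ queries and at the output. The output is then either infeasible or a point of $Q_0$. Hence $N+1\ge\frac23e^{\sigma^2m}$.
\end{proof}

In particular, unless $\mathrm P=\mathrm{NP}$, two-stage linear programs with objective $\rho$ can be solved in polynomial time to every fixed accuracy if and only if $\rho$ is risk averse.

The threshold is often explicit. Consider a distortion functional $\rho_g(Z)=\int_0^1g(\P(Z>t))\,dt$, where $g$ is continuous and nondecreasing with $g(0)=0$. If $\hat g$ is the concave envelope of $g$, then
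\[
\Delta(\rho_g)=\max_s\{\hat g(s)-g(s)\}.
\]
The upper bound holds because $\rho_{\hat g}$ is risk averse and $0\le\rho_{\hat g}-\rho_g\le\max(\hat g-g)$. For the lower bound, write $\hat g(s)=\theta g(s_1)+(1-\theta)g(s_2)$ with $s=\theta s_1+(1-\theta)s_2$ and $s_1\ge s_2$. Let $V$ be Bernoulli$(s)$, and let $\P(U>t)$ equal $s_1$ on $[0,\theta)$ and $s_2$ on $[\theta,1)$. Then $U\preceq V$ and $\rho_g(U)-\rho_g(V)=\hat g(s)-g(s)$.

\section{Dependence on the Accuracy}

In this section, we determine when the factor $e^{C/\sqrt\delta}$ in Theorem~\ref{thm:upper} can be replaced by a polynomial. It can for all nested compositions. In general the answer is given by a Helly number, and for some functionals the factor cannot be improved.

\subsection{Nested Compositions of Expectations}

Call $\rho$ \emph{nested} if, for some $d\ge0$ and $k\ge1$,
\begin{equation}\label{nested}
\rho(Z)=\min_{y_0\in[0,1]^d}f(y_0,y_1,\dots,y_k),\qquad y_j=\E[f_j(Z,y_0,\dots,y_{j-1})],\quad j=1,\dots,k,
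\end{equation}
where the real functions $f,f_1,\dots,f_k$ are bounded and H\"older continuous with some exponent $\nu\in(0,1]$. The arguments range over compact sets, so it is enough that the layers be H\"older there. This class contains \eqref{semidev}, CVaR, the mean-variance criterion, the nonconvex example of Section~1, and the composite risk functionals of \cite{DPR} with H\"older layers.

\begin{theorem}\label{thm:nested}
If $\rho$ is nested and risk averse, there is a constant $C_\rho$ such that
\[
N_\rho(\epsilon,R,n)\le C_\rho R^2\epsilon^{-C_\rho}\qquad\text{for all }\epsilon\in(0,1),\ R\ge1,\ n\ge1.
\]
The method uses $\mathrm{poly}(R,1/\epsilon)$ projections, vector operations, evaluations of the layers, and linear programs of size $\mathrm{poly}(1/\epsilon)$. Consequently, a nested functional has oracle complexity polynomial in $n$, $R$ and $1/\epsilon$ if and only if it is risk averse.
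\end{theorem}
\begin{proof}
Fix $\delta\in(0,1)$. Consider vectors $\hat y=(\hat y_0,\dots,\hat y_k)$ whose coordinates are multiples of $1/K$, with $\hat y_0\in[0,1]^d$. Let $\cM(\hat y)$ be the polytope of laws $\mu$ on $\{0,\alpha_1,\dots,\alpha_K\}$ such that
\[
\big|\E_\mu[f_j(Z,\hat y_0,\dots,\hat y_{j-1})]-\hat y_j\big|\le1/K,\qquad j=1,\dots,k.
\]
The layers are bounded, so only $M=O(K^{d+k})$ vectors $\hat y$ need to be considered. Implied constants in this proof depend on $\rho$.

Let $\mu\in\cM(\hat y)$ and $\|y_0-\hat y_0\|_\infty\le1/K$, and compute $y_1,\dots,y_k$ from $\mu$ and $y_0$ by \eqref{nested}. Induction on $j$ gives $|y_j-\hat y_j|=O(\delta^{\nu^j})$. Hence $|f(y)-f(\hat y)|\le\zeta$, where $\zeta=O(\delta^{\nu^{k+1}})$. The same induction gives $\omega(3\delta)=O(\delta^{\nu^{k+1}})$. We draw two conclusions.
\begin{itemize}
\item[(i)] Every $\mu\in\cM(\hat y)$ has $\rho(\mu)\le f(\hat y)+\zeta$. To see this, take $y_0=\hat y_0$.
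\item[(ii)] Every law $\mu$ on the grid lies in some $\cM(\hat y)$ with $f(\hat y)\le\rho(\mu)+\zeta$. To see this, round an optimal $y_0$, and then define $\hat y_1,\dots,\hat y_k$ by rounding the successive expectations.
\end{itemize}

For each nonempty $\cM(\hat y)$, run Algorithm~\ref{alg:test} with $\cB=\{a_\mu:\mu\in\cM(\hat y)\}$ and $\beta=1/(3M)$. Choosing $b_t=a_{\mu_t}$ is a linear program, because for these laws the minimum in \eqref{curve} may be taken over the grid. Among the accepting runs, return the output of one with least $f(\hat y)$.

With probability at least $2/3$, Lemma~\ref{lem:test} holds in all runs with $x^\circ=x^*$. Let $\mu^*$ be the law of $Z_{x^*}$ rounded up to the grid, and let $\hat y^*$ be given by (ii). Since $a_{x^*}\le a_{\mu^*}$, the run for $\hat y^*$ accepts. The selected $\hat y$ therefore has $f(\hat y)\le\rho^*+\omega(\delta)+\zeta$.

In the selected run, the mixture $\bar\mu=\frac1T\sum_t\mu_t$ lies in $\cM(\hat y)$. Tail curves are concave in the law, so $a_{\bar x}\le\bar b+3\delta\le a_{\bar\mu}+3\delta$. By Lemma~\ref{lem:relax} and (i),
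\[
\rho(Z_{\bar x})\le\rho(\bar\mu)+\omega(3\delta)\le\rho^*+2\zeta+2\omega(3\delta).
\]
The error is at most $\epsilon$ for some $\delta$ that is polynomial in $\epsilon$. This proves the upper bound. The converse follows from Theorem~\ref{thm:tri}.
\end{proof}

\subsection{Characterization by a Helly Number}\label{sec:helly}

In this subsection, $\rho$ is continuous and risk averse on the laws on $[0,2]$, and $\omega$ is its modulus there. Their tail curves form the set $2\cA\supseteq\cA$. Lemmas~\ref{lem:relax} and~\ref{lem:hide} hold on this range with the same proofs. We write $N^{(2)}_\rho$ for the complexity when losses lie in $[0,2]$.

A \emph{spectral inequality} is a constraint $\ip{\lambda}{a}\ge z$ on a curve $a$. Up to normalization, it is a lower bound on a mixture of CVaRs. Let $h_\rho(\epsilon)$ be the least integer $h\ge1$ with the following property, for every level $\ell$ and every finite family of spectral inequalities:
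\begin{quote}
if each subfamily of size at most $h$ has a solution $a\in\cA$ with $\rho(a)\le\ell$, then the whole family has a solution $b\in2\cA$ with $\rho(b)\le\ell+\epsilon$.
\end{quote}
This number depends only on the sublevel sets of $\rho$ and on $\epsilon$.

It is finite, and in fact $h_\rho(\epsilon)\le|\cN_\delta|$ whenever $\omega(\delta)\le\epsilon$. Indeed, suppose that a family has no solution of risk at most $\ell+\epsilon$. Pick one violated inequality for each member of $\cN_\delta$ of risk at most $\ell+\epsilon$. If $a\in\cA$ solved this subfamily with $\rho(a)\le\ell$, then $a^+$ would solve it too, with $\rho(a^+)\le\ell+\epsilon$. This is impossible.

The next lemma adapts the centerpoint bound of \cite{BO}.

\begin{lemma}\label{lem:center}
Let $S'\subseteq\cA$ be finite and nonempty, with $\rho\le\ell$ on $S'$. There is $b\in2\cA$ with $\rho(b)\le\ell+\epsilon$ such that, for every $\lambda$, at least $|S'|/h_\rho(\epsilon)$ members $a\in S'$ satisfy $\ip{\lambda}{a}\le\ip{\lambda}{b}$.
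\end{lemma}
\begin{proof}
Write $h=h_\rho(\epsilon)$. Let $z_\lambda$ be the $\lceil|S'|/h\rceil$-th smallest of the numbers $\ip{\lambda}{a}$, $a\in S'$. The inequality $\ip{\lambda}{\cdot}\ge z_\lambda$ is violated by fewer than $|S'|/h$ members of $S'$. Any $h$ of these inequalities therefore have a common solution in $S'$. By the definition of $h$, any finite number of them have a solution in the compact set $\{b\in2\cA:\rho(b)\le\ell+\epsilon\}$. Hence all of them do.
\end{proof}

\begin{algorithm}[ht]
\caption{The Centerpoint Elimination Method}\label{alg:center}
\begin{algorithmic}
\State \textbf{Input:} $\epsilon,\delta$. Set $h=h_\rho(\epsilon/3)$, $J=\lceil2h\Lambda_\delta\rceil$ and $S=\cN_\delta$.
\While{$S\neq\emptyset$}
\State Let $\ell$ be the $\lceil|S|/2\rceil$-th smallest of the numbers $\rho(a)$, $a\in S$.
\State Obtain $b$ from Lemma~\ref{lem:center} for $S'=\{a\in S:\rho(a)\le\ell\}$ and accuracy $\epsilon/3$.
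\State Run Algorithm~\ref{alg:test} with $\cB=\{b\}$ and $\beta=1/(3J)$.
\State If it accepts, record $\bar x$ and delete all $a\in S$ with $\rho(a)\ge\ell$.
\State If it rejects, delete all $a\in S$ with $\ip{\bar\lambda}{a}\le\ip{\bar\lambda}{b}$.
\EndWhile
\State \textbf{Output:} the last recorded point, or any point of $X$ if there is none.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:helly}
Let $\delta\in(0,1)$ satisfy $\omega(3\delta)\le\epsilon/3$, and let $h=h_\rho(\epsilon/3)$.
\begin{itemize}
\item[(a)] $N_\rho(\epsilon,R,n)\le C\,h\,\delta^{-5/2}\big(R^2+\ln(2h/\delta)\big)$ for all $R\ge1$ and $n$.
\item[(b)] $N^{(2)}_\rho(\epsilon,R,n)\ge C^{-1}\delta^{1/2}\,h_\rho(2\epsilon)-1$ whenever $R\ge2\sqrt K$ and $n\ge K$.
\end{itemize}
\end{theorem}
\begin{proof}
\emph{(a)} Each round of Algorithm~\ref{alg:center} deletes at least half of $S$ on acceptance, and at least $|S'|/h\ge|S|/(2h)$ members on rejection. There are thus at most $J$ rounds, which gives the stated number of calls.

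Apply Lemma~\ref{lem:test} in each round, conditionally on the past, with $x^\circ=x^*$. With probability at least $2/3$, its conclusions hold in all rounds. A rejection then gives $\ip{\bar\lambda}{a_{x^*}^+}\ge\ip{\bar\lambda}{a_{x^*}}>\ip{\bar\lambda}{b}$, so it does not delete $a_{x^*}^+$. This curve is therefore deleted in an accepting round, whose level satisfies $\ell\le\rho(a_{x^*}^+)\le\rho^*+\omega(\delta)$. Later rounds have smaller levels. By Lemma~\ref{lem:relax}, the output has risk at most $\rho^*+\omega(\delta)+\epsilon/3+\omega(3\delta)\le\rho^*+\epsilon$.

\emph{(b)} Put $h'=h_\rho(2\epsilon)-1$. We may assume $h'\ge1$. By minimality, there are a level $\ell$ and a finite family of inequalities $\ip{\lambda_j}{a}\ge z_j$ with two properties. Each subfamily of size at most $h'$ has a solution in $\cA$ of risk at most $\ell$. Every solution of the whole family in $2\cA$ has risk greater than $\ell+2\epsilon$. Passing from $a$ to $a^+$ shows that each subfamily of size at most $h'$ has a solution in
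\[
S=\{a\in\cN_\delta:\rho(a)\le\ell+\epsilon\}.
\]

We first thin out $S$ by the greedy covering procedure. Put $\theta=\Lambda_\delta/h'$. As long as some inequality is violated by more than a fraction $\theta$ of the current set, delete its violators. During the first $h'$ steps the set stays nonempty. After $h'$ steps its size would be at most $|S|e^{-\theta h'}<1$. So the procedure stops earlier, at a nonempty set $S'$ in which each inequality is violated by a fraction at most $\theta$.

Let $X=\{x\in\R^K:1\ge x_1\ge\dots\ge x_K\ge0\}$, and let $\xi$ be uniform on $\{1,\dots,K\}$. The tail curve $b_x$ of the variable $x_\xi$ is linear in $x$. By Lemma~\ref{lem:net}, each member of $S'$ equals $b_v$ for some $v\in X$. Choose this member uniformly at random. With $\iota(\alpha)=\alpha$, define
\begin{gather*}
p_j(x)=\frac{z_j-\ip{\lambda_j}{b_x}}{\ip{\lambda_j}{\iota}},\qquad P_0(x)=\max\Big\{0,\max_jp_j(x)\Big\},\\
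P_v(x)=\max\Big\{0,\max_{j:\,p_j(v)\le0}p_j(x)\Big\}.
\end{gather*}
Set $F_0(x,\xi)=x_\xi+P_0(x)$ and $F_v(x,\xi)=x_\xi+P_v(x)$.

Each single inequality has a solution in $\cA$, so $z_j\le\ip{\lambda_j}{\iota}$ and $p_j\le1$. The losses thus lie in $[0,2]$. Each $-\nabla p_j$ is a probability vector, so we may take $L=2$ and $D=\sqrt K$.

The curve of $F_0(x,\xi)$ is $b_x+P_0(x)\iota\in2\cA$. It satisfies all the inequalities, so its risk exceeds $\ell+2\epsilon$. On the other hand, $F_v(v,\xi)=v_\xi$ has risk at most $\ell+\epsilon$.

Order the affine pieces, with the zero piece first, and let the oracle use the gradient of the first maximizing piece. At a given $x$, the two oracles agree unless the first maximizing piece of $P_0$ is absent from $P_v$. This means that $b_v$ violates one particular inequality, which has probability at most $\theta$. Lemma~\ref{lem:hide} gives $N_\rho^{(2)}\ge2h'/(3\Lambda_\delta)-1$.
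\end{proof}

If $\rho$ is H\"older in $W_1$, then $\delta$ is polynomial in $\epsilon$. The two bounds then differ by a polynomial factor, and by constant factors in the accuracy and the range. For positively homogeneous $\rho$ the range is immaterial, since $N^{(2)}_\rho(\epsilon,R,n)=N_\rho(\epsilon/2,R/2,n)$.

Together, Theorems~\ref{thm:tri} and~\ref{thm:helly} give the following criterion. Let $\rho$ be defined on all bounded nonnegative losses and be H\"older on each bounded range. Its oracle complexity is polynomial in $n$, $R$ and $1/\epsilon$ on every bounded range if and only if it is risk averse and each rescaling $Z\mapsto\rho(BZ)$ has Helly number polynomial in $1/\epsilon$.

\subsection{The Hardest Risk Averse Functionals}

For a Lipschitz risk averse functional, Theorem~\ref{thm:upper} gives $N_\rho\le R^2\exp(O(\epsilon^{-1/2}))$. One fixed functional attains this exponent.

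\begin{theorem}\label{thm:worst}
Let $\psi(s)=2s-|s|$ and $a^0(\alpha)=\alpha/2-\alpha^2/4$. The functional
\[
\rho_\star(Z)=\int_0^1\psi\big(a_Z(\alpha)-a^0(\alpha)\big)\,d\alpha
\]
is risk averse and $3$-Lipschitz in $W_1$. For all small $\epsilon$ and $n\ge\epsilon^{-1/2}$, we have $\ln N_{\rho_\star}(\epsilon,1,n)=\Theta(\epsilon^{-1/2})$.
\end{theorem}
\begin{proof}
The slopes of $\psi$ lie in $[1,3]$. This gives the first claim, and Theorem~\ref{thm:upper} then gives the upper bound. It also shows that adding a constant $t\ge0$ to a loss raises $\rho_\star$ by at least $t/2$.

Fix a nonzero $g\in C^2[0,1]$ with $\int g=0$ and $|g''|\le1/2$, such that $g$ and $g'$ vanish at both endpoints. Then $|g'|\le1/2$ and $\gamma:=\int|g|\in(0,1/2]$. Take $X=\Sigma$ with $r=2$, $\sigma=1/2$ and $m\ge3$, and put $s_i=x_{i1}-x_{i2}\in[-1,1]$. Define
\[
q_x(u)=\frac{1-u}{2}+\frac{s_i}{m}\,g'(mu-i+1)\qquad\text{for }u\in\Big[\frac{i-1}m,\frac im\Big].
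\]
This function is continuous and nonincreasing, from $1/2$ to $0$. On the $i$th interval its tail curve is $a^0(\alpha)+s_im^{-2}g(m\alpha-i+1)$. Its risk is therefore $-\gamma m^{-3}\|s\|_1$.

Let $\xi$ be uniform on $[0,1]$. Put $F_v(x,\xi)=q_x(\xi)+d_v(x)/4$, and define $F_0$ likewise. These losses are convex and lie in $[0,1]$, and $LD\le1/\sqrt m+\sqrt2/4\le1$. The risk of $F_v$ at $x=v$ is $-\gamma/m^2$.

By \eqref{dist}, $\|s\|_1/m\le\sqrt2\,\|x-x^0\|/\sqrt m\le\sqrt2\,(1/2+d_0(x))$. Since $\sqrt2\gamma/m^2\le1/8$, the risk of $F_0$ at any $x$ is at least
\[
-\frac{\sqrt2\,\gamma}{m^2}\Big(\frac12+d_0(x)\Big)+\frac{d_0(x)}8\ \ge\ -\frac{\gamma}{\sqrt2\,m^2}\ >\ -\frac{\gamma}{m^2}+\frac{\gamma}{4m^2}.
\]
Take $m=\lfloor\sqrt{\gamma/(4\epsilon)}\rfloor$, so that $\gamma/(4m^2)\ge\epsilon$ and $2m\le n$. Lemmas~\ref{lem:hide} and~\ref{lem:vertex} give $N_{\rho_\star}(\epsilon,1,n)\ge\frac23e^{m/4}-1$.
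\end{proof}

\section{Conclusion}

We have classified the continuous law-invariant risk functionals by the cost of minimizing them over bounded convex losses. Risk aversion is necessary and sufficient for polynomial complexity at every fixed accuracy. This holds in the stochastic oracle model and, unless $\mathrm P=\mathrm{NP}$, for two-stage linear programs. When risk aversion fails, the gap $\Delta(\rho)$ is the exact limit of polynomial-time approximation. When it holds, a Helly number governs the dependence on the accuracy, and this dependence is polynomial for all nested compositions.

Our upper bounds assume bounded losses and subgradients, and for particular convex measures their exponents do not improve on specialized methods such as \cite{LCDS,JLZ}. Algorithm~\ref{alg:center} saves oracle calls but stores an exponentially large net. It would be interesting to replace boundedness by moment conditions, and to find a counterpart of Theorem~\ref{thm:helly} for running time.

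\end{document}
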